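# A DEGENERATION FORMULA OF GW-INVARIANTS IN K-THEORY AND COBORDISM

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We lift J. Li's degeneration formula from rational cycles to structure sheaves. In every genus, the structure sheaf of the derived moduli of stable maps to the degenerate fiber has a finite filtration. Its graded pieces are line bundles on fiber products of moduli of relative maps. This gives a degeneration formula for quantum K-invariants over the integers, with no multiplicities and no correction term. We also obtain a closed formula for an arbitrary formal group law.

## 0. INTRODUCTION

The degeneration formula of [Li2] was conceived as a counterpart of Donaldson–Floer theory. It is an identity of cycles with rational coefficients. In this paper we prove a version for complexes of sheaves, and deduce formulas for virtual structure sheaves and for cobordism classes.

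We work over $\mathbb C$, in the setting of [Li2]. Thus $W\to C$ is a projective morphism from a smooth variety to a smooth curve. It is smooth away from $0\in C$, and $W_0=Y_1\cup_D Y_2$ is a reduced union of two smooth varieties meeting transversally in a smooth connected divisor. We fix a relatively ample class $H$, and a type $\Gamma=(g,k,d)$ recording the genus, the number of markings and the $H$-degree.

Li's formula is a sum over a finite set $\bar\Omega$ of splittings $\eta$ of $\Gamma$. A splitting consists of two relative types $\Gamma_1,\Gamma_2$ with the same contact orders $\mu_1,\dots,\mu_\ell$, which glue to a connected curve of type $\Gamma$. The term indexed by $\eta$ has weight $\prod\mu_j/|\mathrm{Eq}(\eta)|$, where $\mathrm{Eq}(\eta)\subset S_\ell$ is the symmetry group of $\eta$.

Our formula for virtual structure sheaves is

$$\mathcal O^{\rm vir}_{\mathbf M_0}=\sum_{\eta\in\bar\Omega}\Phi_{\eta*}\Delta_\eta^!\Big(\mathcal O^{\rm vir}_{\mathbf M_{1,\eta}}(-\partial)\boxtimes\mathcal O^{\rm vir}_{\mathbf M_{2,\eta}}\Big).\tag{0.1}$$

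It holds in the Grothendieck group of coherent sheaves, with integer coefficients. Its numerical form computes the quantum K-invariants [Lee] of a smooth fiber:

$$\big\langle V_1\mathbb L^{n_1},\dots,V_k\mathbb L^{n_k}\big\rangle^{W_t}_\Gamma=\sum_{\eta\in\bar\Omega}\chi\big(D_\eta,\ \Psi^c_{1,\eta}\otimes\Psi_{2,\eta}\big).\tag{0.2}$$

For an oriented theory with formal group law $F(u,v)=u+vG(u,v)$, such as rational algebraic cobordism, we obtain

$$[\mathbf M_0]^{\rm vir}=\sum_{\eta\in\bar\Omega}\Phi_{\eta*}\Big(G\big(c_1(B_1),c_1(B_1^{-1}B_2^{-1})\big)\cap\Delta_\eta^!\big([\mathbf M_{1,\eta}]^{\rm vir}\times[\mathbf M_{2,\eta}]^{\rm vir}\big)\Big).\tag{0.3}$$

The notation is as follows. The stack $\mathbf M_0$ parameterizes stable maps to twisted expansions of $W_0$. The stack $\mathbf M_{i,\eta}$ parameterizes relative maps of type $\Gamma_i$ to $(Y_i,D)$, modulo $\mathrm{Eq}(\eta)$. The locus in it where the target is expanded is the zero locus $\partial$ of a section of a line bundle $B_i$. Evaluation at the relative points takes values in the smooth proper stack

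$$D_\eta=\big[D_{\mu_1}\times\dots\times D_{\mu_\ell}/\mathrm{Eq}(\eta)\big],$$

where $D_m$ is the gerbe of $m$-th roots of $N_{D/Y_1}$. We write $\Delta_\eta$ for the diagonal of $D_\eta$ and $\Phi_\eta$ for the gluing morphism. The complex $\Psi_{i,\eta}$ is the direct image on $D_\eta$ of the insertions on the $i$-th side. The superscript $c$ indicates the twist by $-\partial$.

Two features of these formulas should be noted. First, Li's weight has been absorbed by the stack $D_\eta$, whose K-group plays the role of the Floer group. Secondly, the components of $\mathbf M_0$ overlap, and K-theory sees all of their intersections. These contributions add up to a single line bundle on one side, because the singular divisors of an expanded target are linearly ordered.

The proof has three steps. We twist all singular divisors by the same index $r$ and extract an $r$-th root of the parameter of $C$. This makes the special fiber of the moduli the pull back of a *reduced* normal crossing divisor. We then order its components by a weight, which produces the filtration. Lastly, we identify each component, with its derived structure, as a fiber product over $D_\eta$.

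The cohomological formula is due to Li–Ruan [LR], Ionel–Parker [IP] and J. Li [Li2]. The use of twisted expansions is due to Abramovich–Fantechi [AF]. We rely on their properness theorem, and Proposition 3.2 is a derived form of their gluing. Weighted expansions come from Li–Wu [LW]. For moduli of sheaves and quasimaps, where no contact orders occur, degeneration formulas are known in K-theory [Ok, Qu] and, for stable pairs, in cobordism [Sh]. In [Ok] the overlaps are accounted for by the inverse of a gluing operator, as in the splitting axiom of [Lee]. Derived structure sheaves were used to categorify GW-theory in [MR]. To our knowledge, (0.1)–(0.3) are new for stable maps.

The results refine [Li2] for the same class of degenerations. We do not treat fibers with triple points, and we do not reconstruct the relative K-invariants from absolute ones.

Section 1 sets up the moduli stacks, and Section 2 defines the relative invariants. We prove (0.1) and (0.2) in Section 3, and (0.3) in Section 4. The Appendix contains two examples. All fiber products of derived stacks, and all functors on complexes, are derived.

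## 1. Stable maps to twisted expansions

### 1.1. Twisted expansions

After shrinking $C$, we choose an étale function $t:C\to\mathbf A^1$ vanishing only at $0$. Let $y_1$ be the canonical section of $\mathcal O(Y_1)$, and let $y_2$ be the section of $\mathcal O(-Y_1)$ with $y_1y_2=t$. Fix $r\ge1$ and put $C'=\{s^r=t\}$.

Let $\mathcal W$ be the stack over $W\times_CC'$ classifying the following data:

- a line bundle $M$;
- sections $x_1$ of $M$ and $x_2$ of $M^{-1}$ with $x_1x_2=s$;
- an isomorphism $M^r\cong\mathcal O(Y_1)$ under which $x_i^r=y_i$.

Near $D$ this replaces $y_1y_2=s^r$ by $[\{x_1x_2=s\}/\boldsymbol\mu_r]$, and elsewhere it changes nothing. Thus $\mathcal W$ is smooth, and $\mathcal W_s=W_t$ for $s\ne0$. The special fiber is $\mathcal Y_1\cup_{\mathcal D}\mathcal Y_2$, where $\mathcal Y_i$ is the $r$-th root stack of $(Y_i,D)$ and $\mathcal D=D_r$. The data $(M,x_1,x_2)$ define a smooth morphism

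$$\mathcal W\longrightarrow\mathcal A=C'\times_{\mathbf A^1}[\mathbf A^2/\mathbf G_m].$$

We apply the construction of expansions of [Li1], in the form given in [ACFW]. Put

$$\mathfrak T_n=\big[(C'\times_{\mathbf A^1}\mathbf A^{n+1})/\mathbf G_m^n\big],\qquad s=s_0s_1\cdots s_n,$$

where $\mathbf G_m^n$ is the group of diagonal matrices of determinant one. Over $\mathfrak T_n$ there is a family $\mathcal W[n]$, pulled back from a family $\mathcal A[n]$ of expansions of $\mathcal A$.

Consider a point at which exactly $s_{a_1},\dots,s_{a_j}$ vanish, with $a_1<\dots<a_j$. The fiber there is a chain starting with $\mathcal Y_1$ and ending with $\mathcal Y_2$. It has $j$ singular divisors, labelled in order by $a_1,\dots,a_j$. Its middle components are $\mathbf P^1$-bundles over $\mathcal D$, which we call bubbles. The stack $\mathfrak T_n$ is étale over the stack $\mathfrak T$ of all expansions. It classifies strictly increasing labellings of the singular divisors by elements of $\{0,\dots,n\}$.

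Likewise there are expanded pairs $\mathcal Y_i[n]$ over $\mathfrak S_n=[\mathbf A^n/\mathbf G_m^n]$. Their singular divisors are labelled by elements of $\{0,\dots,n-1\}$. Their distinguished divisor is $\mathcal D\times\mathfrak S_n$. We have

$$\{s_a=0\}=\mathfrak S_a\times\mathfrak S_{n-a}\subset\mathfrak T_n,\tag{1.1}$$

and over this locus $\mathcal W[n]$ is the union of $\mathcal Y_1[a]$ and $\mathcal Y_2[n-a]$ along $\mathcal D$.

Let $L_a=\mathcal O(\{s_a=0\})$. Let $B$ be the line bundle on $\mathfrak S_n$ associated with the union $\partial$ of the coordinate hyperplanes. On (1.1) we then have

$$L_0\cdots L_{a-1}=B_1,\qquad L_a=B_1^{-1}B_2^{-1}.\tag{1.2}$$

The second equality holds because $L_0\cdots L_n$ is trivial.

### 1.2. Transversal maps

Twisted curves are always balanced, and their ordinary markings are untwisted.

**Definition 1.1.** Let $f:X\to Z$ be a representable map from a twisted curve to an expansion of $\mathcal W$. We call $f$ *transversal* if the induced map to the expansion of $\mathcal A$ is smooth at all points lying over the singular divisors.

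For an expanded pair we impose the same condition over the distinguished divisor as well. Its preimage must consist of $\ell$ marked gerbes, of orders $r/\mu_1,\dots,r/\mu_\ell$.

A transversal map is *stable* if its automorphism group is finite. Automorphisms are allowed to rescale the bubbles.

Transversality is an open condition. Li's moduli spaces of types $\Gamma,\Gamma_1,\Gamma_2$, for $\eta\in\bar\Omega$, are of finite type. So only finitely many contact orders occur in them, at nodes or at relative points. **From now on, $r$ is a proper multiple of each of these contact orders.**

**Theorem 1.2** ([AF, §3]). *Stable transversal maps of type $\Gamma$ form a Deligne–Mumford stack proper over $C'$. Stable transversal relative maps of type $\Gamma_i$ form a proper Deligne–Mumford stack.*

In the language of [AF], we use the twisting choice that assigns to a collection of contact orders their least common multiple with $r$. All the twisting indices that occur are then equal to $r$. The first stack of [AF] lies over $[C'/\boldsymbol\mu_r]$, and ours is its pull back to $C'$.

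We next label the singular divisors canonically. Cut the domain of a stable transversal map at all the nodes lying over some of the singular divisors. A connected piece of degree $d'$ and genus $g'$, with $n'$ markings and cut points, is given the *weight*

$$3d'+2g'-2+n'.$$

We extend the weight additively to disjoint unions. It is also additive under gluing. The whole curve has weight $w=3d+2g-2+k$.

**Lemma 1.3.** *The part of the curve lying in $\mathcal Y_1$ or $\mathcal Y_2$ has non-negative weight. The part lying in any bubble has positive weight.*

*Proof.* A connected piece with $d'>0$ has positive weight. So does a piece on which the map is constant, by stability.

Any other piece lies in a bubble and covers one of its fibers. It meets both ends of that fiber, so $2g'-2+n'\ge0$. Suppose that equality holds. Then $g'=0$ and $n'=2$, so there is exactly one non-constant component. Stability excludes contracted components. Hence the piece is a totally ramified cover of the fiber, and it is invariant under rescaling.

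If a bubble were empty, or contained only such pieces, the automorphism group would be infinite. ∎

We label each singular divisor by the weight of the part of the curve on its $\mathcal Y_1$ side. This label is locally constant wherever the divisor persists. By Lemma 1.3 the labels are strictly increasing and lie in $\{0,\dots,w\}$. Therefore the morphism from the moduli stack to $\mathfrak T$ lifts to $\mathfrak T_w$. In the same way, the moduli of relative maps of weight $a$ maps to $\mathfrak S_a$.

### 1.3. Derived structures

The stack $\mathfrak M^{\rm tw}$ of twisted prestable curves is smooth [Ol]. Over $\mathfrak M^{\rm tw}\times\mathfrak T_w$, form the derived stack of maps from the universal curve to $\mathcal W[w]$; it is algebraic by [HLP]. Let $\mathbf M$ be the open substack of stable transversal maps of type $\Gamma$ that carry the labelling above. Its truncation is the first stack of Theorem 1.2. We define $\mathbf M(\mathcal Y_i,\Gamma_i)$ in the same way.

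Let $f:X\to Z$ be a point of one of these stacks, with ordinary markings $p_j$. Writing $T$ for tangent complexes, put

$$N_f=\mathrm{Cone}\Big(T_X\big(-\textstyle\sum p_j\big)\to f^*T_Z\Big).$$

This complex is perfect. Away from the $p_j$ it equals $T_{X/Z}[1]$.

**Lemma 1.4.** *The morphisms $\mathbf M\to\mathfrak T_w$ and $\mathbf M(\mathcal Y_i,\Gamma_i)\to\mathfrak S_a$ are quasi-smooth. Their tangent complex at $f$ is $R\Gamma(X,N_f)$.*

*Proof.* Relative to the curve and the target, the tangent complex is $R\Gamma(X,f^*T_Z)$. The complex $f^*T_Z$ has amplitude $[0,1]$. By transversality its first cohomology sheaf has finite support. Hence $R\Gamma(X,f^*T_Z)$ has amplitude $[0,1]$. Since $\mathfrak M^{\rm tw}$ is smooth, the first claim follows.

The tangent complex of $\mathfrak M^{\rm tw}$ is $R\Gamma(X,T_X(-\sum p_j))[1]$. No twist is needed at a relative marking: its stabilizer acts non-trivially on the tangent line, because $r>\mu_j$. The transitivity triangle gives the second claim. ∎

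The virtual structure sheaf of a quasi-smooth stack is the class $\mathcal O^{\rm vir}=\sum_i(-1)^i[\pi_i\mathcal O]$ on its truncation. For $s\ne0$, the fiber $\mathbf M_s$ is the usual derived moduli of stable maps to $W_t$. Its virtual structure sheaf is that of [Lee]; see [MR]. We let $\mathbf M_0$ be the fiber over $s=0$.

## 2. Relative invariants

### 2.1. The evaluation morphism

**Lemma 2.1.** *Let $m$ divide $r$. The derived stack of representable maps $\Sigma\to\mathcal D$ from gerbes $\Sigma$ of order $r/m$ is $D_m$. Its tangent complex is $R\Gamma(\Sigma,T_{\mathcal D})$.*

*Proof.* Such a map identifies the band of $\Sigma$ with the subgroup $\boldsymbol\mu_{r/m}\subset\boldsymbol\mu_r$. By [AGV, §3], the classical stack is the rigidification of $\mathcal D$ along this subgroup, which is $D_m$.

The tangent complex is $R\Gamma(\Sigma,T_{\Sigma/\mathcal D}[1])=R\Gamma(\Sigma,T_{\mathcal D})$. It is concentrated in degree zero. So the derived stack is smooth, and hence classical. ∎

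Restricting a relative map to its marked gerbes defines a morphism $\mathbf M(\mathcal Y_i,\Gamma_i)\to\prod_jD_{\mu_j}$. The group $\mathrm{Eq}(\eta)$ acts by renumbering these gerbes. Passing to quotients, we get a proper morphism

$$\mathbf q_i:\mathbf M_{i,\eta}=[\mathbf M(\mathcal Y_i,\Gamma_i)/\mathrm{Eq}(\eta)]\longrightarrow D_\eta.$$

If $\Gamma_i$ is empty, then $\mathbf M_{i,\eta}$ is a point.

Let $V_1,\dots,V_k$ be vector bundles on $W$, and let $n_1,\dots,n_k$ be integers. Write $\mathbb L_j$ for the cotangent line at the $j$-th marking, and put

$$\mathcal F=\bigotimes_j\mathrm{ev}_j^*V_j\otimes\mathbb L_j^{n_j}.$$

Let $\mathcal F_i$ be the same product on $\mathbf M_{i,\eta}$, taken over the markings of $\Gamma_i$.

**Definition 2.2.** The relative invariants of $(Y_i,D)$ are

$$\Psi_{i,\eta}=\mathbf q_{i*}\mathcal F_i,\qquad\Psi^c_{i,\eta}=\mathbf q_{i*}\big(\mathcal F_i\otimes B_i^{-1}\big).$$

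These are bounded coherent complexes on the smooth stack $D_\eta$, so they are perfect.

### 2.2. Independence of the twisting index

**Proposition 2.3.** *The complexes $\Psi_{i,\eta}$ and $\Psi^c_{i,\eta}$ do not depend on $r$.*

*Proof.* It suffices to compare $r$ with a multiple $er$. Let $\rho:\mathfrak S_a\to\mathfrak S_a$ raise each coordinate to the power $e$. After base change by $\rho$, the expansion $Z'$ of index $er$ maps to the expansion $Z$ of index $r$. This map is an isomorphism away from the singular and distinguished divisors.

Send $f:X\to Z$ to $f':X\times_ZZ'\to Z'$. By transversality this is again a transversal map from a twisted curve. We obtain a morphism

$$\mathbf M^{(r)}_{i,\eta}\times_{\mathfrak S_a,\rho}\mathfrak S_a\longrightarrow\mathbf M^{(er)}_{i,\eta}$$

compatible with $\mathbf q_i$ and $\mathcal F_i$. On truncations it is an isomorphism, with inverse given by relative coarse moduli spaces [AF, §4].

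The complex $N_{f'}$ is the pull back of $N_f$, so the two have the same cohomology. By Lemma 1.4 the morphism is étale, and hence an equivalence.

Finally, $\rho_*\mathcal O=\mathcal O$ and $\rho_*\mathcal O(-\partial)=\mathcal O(-\partial)$, as one sees by taking $\boldsymbol\mu_e^a$-invariant monomials. Base change and the projection formula complete the proof. ∎

## 3. The degeneration formula in K-theory

### 3.1. A filtration of the special fiber

For $0\le a\le w$, let $\iota_a:\mathbf N_a\to\mathbf M_0$ be the derived zero locus of $s_a$ in $\mathbf M$.

**Proposition 3.1.** *The structure sheaf of $\mathbf M_0$ has a finite filtration with graded pieces $\iota_{a*}B_1^{-1}$, for $0\le a\le w$.*

*Proof.* On $\mathfrak T_{w,0}=\{s_0\cdots s_w=0\}$, consider the ideals $I_a=(s_0\cdots s_{a-1})$. They decrease from $I_0=\mathcal O$ to $I_{w+1}=0$. The $s_a$ are coordinates on a smooth chart of $\mathfrak T_w$. So multiplication by $s_0\cdots s_{a-1}$ gives an isomorphism

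$$(L_0\cdots L_{a-1})^{-1}\big|_{\{s_a=0\}}\cong I_a/I_{a+1}.$$

By (1.2) the left side is $B_1^{-1}$. Pull this filtration back along the quasi-smooth morphism $\mathbf M_0\to\mathfrak T_{w,0}$, and apply base change. ∎

### 3.2. Cutting a map

A point of $\mathbf N_a$ has a singular divisor labelled $a$. Cutting there gives a splitting $\eta$ in which $\Gamma_1$ has weight $a$. The splitting is locally constant, so $\mathbf N_a$ is a disjoint union of open and closed substacks $\mathbf N_\eta$.

**Proposition 3.2.** *There is an equivalence of derived stacks*

$$\mathbf N_\eta\simeq\mathbf M_{1,\eta}\times_{D_\eta}\mathbf M_{2,\eta}$$

*over $\mathfrak S_a\times\mathfrak S_{w-a}$.*

*Proof.* We first construct the morphism. Let $f:X\to Z$ be a family in $\mathbf N_\eta$ over a derived affine scheme $S$. By (1.1) we have $Z=Z_1\cup_{\mathcal D_S}Z_2$. Put

$$X_i=X\times_ZZ_i,\qquad\Sigma=X\times_Z\mathcal D_S.$$

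Near $\Sigma$, these are base changes of the smooth morphism $X\to\mathcal A[w]_S$ to closed substacks that are flat over $S$. Away from $\Sigma$, each $X_i$ is open in $X$. Hence $X_1$, $X_2$ and $\Sigma$ are flat and proper over $S$. Their fibers are the two halves of the curve and the gerbes at the nodes that join them.

The numberings of these nodes that realize $\eta$ form an $\mathrm{Eq}(\eta)$-torsor. With this torsor, the maps $f_i:X_i\to Z_i$ define points of $\mathbf M_{i,\eta}$. Both have the image $\Sigma\to\mathcal D$ in $D_\eta$. This gives the morphism.

We next show that it is an isomorphism on truncations. Suppose that we are given $f_1$ and $f_2$ over a scheme, together with an identification of their evaluations. The pushout $X_1\cup_\Sigma X_2$ exists and the maps glue [AGV, Appendix A].

By transversality, the tangent lines of the two branches at a new node are pulled back from the two normal bundles of $\mathcal D$. The stabilizer acts on these by inverse characters, so the node is balanced. The glued map is transversal. It is stable exactly when both $f_i$ are, because the torus of (1.1) is the product of the two tori. The two constructions are inverse to each other.

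It remains to compare tangent complexes, relative to $\mathfrak S_a\times\mathfrak S_{w-a}$, at a closed point. Near $\Sigma$ we have $N_f=T_{X/Z}[1]$, and tangent complexes commute with derived base change. Therefore

$$N_f|_{X_i}=N_{f_i},\qquad N_f|_\Sigma=T_{\Sigma/\mathcal D}[1]=f^*T_{\mathcal D}.$$

Tensor the exact sequence $0\to\mathcal O_X\to\mathcal O_{X_1}\oplus\mathcal O_{X_2}\to\mathcal O_\Sigma\to0$ with $N_f$ and take cohomology. This gives a triangle

$$R\Gamma(X,N_f)\to R\Gamma(X_1,N_{f_1})\oplus R\Gamma(X_2,N_{f_2})\to R\Gamma(\Sigma,f^*T_{\mathcal D}).\tag{3.1}$$

Its arrows are restrictions. Since cutting and evaluation are defined by base change, these arrows are their differentials. By Lemmas 1.4 and 2.1, the triangle identifies the tangent complex of $\mathbf N_\eta$ with that of the fiber product.

So the morphism is étale. Being an isomorphism on truncations, it is an equivalence. ∎

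### 3.3. The main theorem

Let $\Phi_\eta$ be the closed immersion of the fiber product of Proposition 3.2 into $\mathbf M_0$. The diagonal $\Delta_\eta$ is quasi-smooth, and $\Delta_\eta^!$ denotes derived pull back along its base change.

**Theorem 3.3.** *The structure sheaf of $\mathbf M_0$ has a finite filtration whose associated graded object is*

$$\bigoplus_{\eta\in\bar\Omega}\Phi_{\eta*}\Delta_\eta^!\big(B_1^{-1}\boxtimes\mathcal O\big).$$

*In particular, (0.1) holds.*

*Proof.* Combine Propositions 3.1 and 3.2. Then take the alternating sum of the homotopy sheaves. ∎

**Corollary 3.4.** *For every $t\ne0$, formula (0.2) holds. Moreover, there is a spectral sequence from*

$$\bigoplus_\eta H^*\big(D_\eta,\Psi^c_{1,\eta}\otimes\Psi_{2,\eta}\big)$$

*to $H^*(\mathbf M_0,\mathcal F)$. For all $s$ near $0$ and all $i$,*

$$\dim H^i(\mathbf M_s,\mathcal F)\le\sum_\eta\dim H^i\big(D_\eta,\Psi^c_{1,\eta}\otimes\Psi_{2,\eta}\big).$$

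*Proof.* The bundle $\mathcal F$ restricts to $\mathcal F_1\boxtimes\mathcal F_2$ on $\mathbf N_\eta$. By base change and the projection formula,

$$R\Gamma\big(\mathbf N_\eta,\mathcal F\otimes B_1^{-1}\big)=R\Gamma\big(D_\eta,\Psi^c_{1,\eta}\otimes\Psi_{2,\eta}\big).$$

The filtration of Theorem 3.3 now gives the spectral sequence.

The morphism $\mathbf M\to C'$ is proper, and $\mathcal F$ is bounded and coherent. So the direct image of $\mathcal F$ is a perfect complex on $C'$, with fibers $R\Gamma(\mathbf M_s,\mathcal F)$. Their Euler characteristic is constant, and the dimensions of their cohomology groups are upper semicontinuous. For $s\neq0$, that Euler characteristic is by definition the left side of (0.2). ∎

The formula extends to twisted theories. Let $\mathcal E$ be an integral combination of the following classes: $T_{\mathbf M/\mathfrak T_w}$, its dual, and the complexes $R\pi_*f^*V$, where $\pi$ is the universal curve and $V$ is a bundle on $W$. On $\mathbf N_\eta$ we have

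$$\mathcal E=\mathcal E_1+\mathcal E_2-\mathcal E_D,$$

where the terms are the analogous classes on $\mathbf M_{1,\eta}$, $\mathbf M_{2,\eta}$ and $D_\eta$. For the tangent complex this follows from Proposition 3.2. For $R\pi_*f^*V$ it follows from the exact sequence preceding (3.1). Thus Theorem 3.3 gives the following.

**Corollary 3.5.** *Let $\lambda$ be a multiplicative characteristic class in K-theory, such as $\Lambda_y$ or a power of the determinant. Insert $\lambda(\mathcal E)$ on the left side of (0.2), $\lambda(\mathcal E_i)$ in the relative invariants, and $\lambda(-\mathcal E_D)$ in the pairing. Then (0.2) remains true.*

For $s\ne0$, the class $T_{\mathbf M/\mathfrak T_w}$ restricts to the virtual tangent bundle of $\mathbf M_s$. So Corollary 3.5 includes a degeneration formula for the virtual $\chi_y$-genus of the moduli of stable maps.

## 4. The degeneration formula in oriented theories

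Let $A$ be the Borel–Moore theory of derived stacks attached in [Kh] to an oriented étale motivic ring spectrum. Rational algebraic cobordism is an example. We use the following properties of $A$.

1. It has localization sequences and is homotopy invariant.
2. It has Gysin maps for quasi-smooth morphisms. These are functorial, and they commute with Chern classes and with push forward along closed immersions.
3. Its first Chern classes satisfy $c_1(LL')=F(c_1(L),c_1(L'))$ for a formal group law $F$.

The virtual class of a quasi-smooth stack is the Gysin pull back of the class of a point. Write $F(u,v)=u+vG(u,v)$. A power series in first Chern classes is understood as a class pulled back from the classifying stack of a torus.

**Theorem 4.1.** *Formula (0.3) holds in $A(\mathbf M_0)$.*

*Proof.* Let $\mathfrak A=[\mathbf A^{w+1}/\mathbf G_m^{w+1}]$. Let $\mathfrak Z_a\subset\mathfrak A$ be the coordinate hyperplanes, and let $\mathfrak Z$ be their union. We claim that in $A(\mathfrak Z)$,

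$$[\mathfrak Z]=\sum_{a=0}^wG\big(c_1(L_0\cdots L_{a-1}),c_1(L_a)\big)\cap[\mathfrak Z_a].\tag{4.1}$$

The complement of $\mathfrak Z$ is a point, so restriction to it is split surjective in all degrees. By localization, the push forward $A(\mathfrak Z)\to A(\mathfrak A)$ is injective. It therefore suffices to check (4.1) on $\mathfrak A$.

There the left side is $c_1(L_0\cdots L_w)$. By the definition of $G$, the $a$-th term on the right is

$$c_1(L_0\cdots L_a)-c_1(L_0\cdots L_{a-1}).$$

The sum telescopes, which proves (4.1).

The morphism $\mathfrak T_w\to\mathfrak A$ is smooth. By Lemma 1.4, the morphism $\mathbf M\to\mathfrak A$ is then quasi-smooth. The preimages of $\mathfrak Z$ and $\mathfrak Z_a$ are $\mathbf M_0$ and $\mathbf N_a$. Pulling back (4.1) and using (1.2), we obtain

$$[\mathbf M_0]^{\rm vir}=\sum_\eta\Phi_{\eta*}\Big(G\big(c_1(B_1),c_1(B_1^{-1}B_2^{-1})\big)\cap[\mathbf N_\eta]^{\rm vir}\Big).$$

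Proposition 3.2 and the functoriality of Gysin maps give

$$[\mathbf N_\eta]^{\rm vir}=\Delta_\eta^!\big([\mathbf M_{1,\eta}]^{\rm vir}\times[\mathbf M_{2,\eta}]^{\rm vir}\big).$$

This completes the proof. ∎

For the multiplicative law $F=u+v-uv$ we have $G=1-u$. With $c_1(L)=1-L^{-1}$, this is the factor $B_1^{-1}$ of (0.1).

For the additive law we have $G=1$. A fiber product over $\prod_jD_{\mu_j}$ is a $\prod_j\boldsymbol\mu_{\mu_j}$-torsor over the corresponding fiber product over $D^\ell$. Together with the quotient by $\mathrm{Eq}(\eta)$, this accounts for Li's weight $\prod\mu_j/|\mathrm{Eq}(\eta)|$.

## 5. Appendix

### 5.1. Constant maps

Take $g=d=0$ and $k=3$. There are no contact orders, so we may take $r=1$. Then $\mathbf M=W$. The non-trivial relative moduli spaces are $Y_1$ and $Y_2$, with $B_i=\mathcal O(D)$. Formula (0.1) reads

$$\mathcal O_{W_0}=\mathcal O_{Y_1}(-D)+\mathcal O_{Y_2}.$$

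Write $F=u+v+uvF_{11}(u,v)$ and $N=N_{D/Y_1}$. Formula (0.3) reads

$$[W_0]=[Y_1]+[Y_2]+F_{11}\big(c_1(N),c_1(N^{-1})\big)\cap[D].$$

This is the double point relation of [LP].

### 5.2. Unramified covers

Let a curve of genus two degenerate to two elliptic curves, and take $(g,k,d)=(4,0,3)$. The stable maps are the connected unramified triple covers. Of these, $40$ are cyclic and $60$ have monodromy $S_3$. The GW-invariant is $60+40/3$, while the K-invariant is $100$.

Consider the splitting with a single contact of order three, for which $D_\eta=B\boldsymbol\mu_3$. Each side has three relative maps, none with automorphisms. So each relative invariant is three copies of the regular representation. Their pairing in (0.2) is $27$.

The splittings with contact orders $(1,1,1)$ contribute the remaining $73$. These consist of the $40$ cyclic covers and $33$ others. Each is counted once, because (0.2) takes invariants under $\mathrm{Eq}(\eta)$ where the cycle formula divides by its order.
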